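# Irreducible admissible mod p representations of GL₂(F) of maximal Gelfand–Kirillov dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F\neq\mathbb Q_p$ be a finite extension of $\mathbb Q_p$, with $p$ arbitrary. We prove that $\mathrm{PGL}_2(F)$ has uncountably many absolutely irreducible admissible mod $p$ representations that are injective over $\mathrm{PGL}_2(\mathcal O_F)$. Their Gelfand–Kirillov dimension is $3[F:\mathbb Q_p]$, the largest possible. They lift to irreducible admissible Banach representations with no infinitesimal character, which disproves a conjecture of Dospinescu and Schraen. We also show that finitely generated admissible representations can have infinite length. One ingredient is the theorem that the mod $p$ Iwasawa algebra of a uniform group with simple Lie algebra is just infinite.

## 1. Introduction

Let $F/\mathbb Q_p$ have degree $d$, ramification index $e$, uniformizer $\varpi$ and residue field $\mathbb F_q$. Put $G=\mathrm{PGL}_2(F)$ and $K=\mathrm{PGL}_2(\mathcal O_F)$. Let $I\supset I_1$ be the upper Iwahori and pro-$p$ Iwahori subgroups, and put
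$$\Pi=\begin{pmatrix}0&1\\ \varpi&0\end{pmatrix},\qquad s=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad t=s\Pi,\qquad J=I\sqcup I\Pi .$$
Then $G=K*_IJ$. An equivariant coefficient system on the tree is the same as a *diagram*: an $I$-map from a $J$-representation to a $K$-representation. Unless stated otherwise, representations are smooth, over a finite field $k\supset\mathbb F_q$.

### What was known

For $F=\mathbb Q_p$, Grosse-Klönne [GK] showed that representations generated by their $I_1$-invariants are equivalent to explicit coefficient systems. In particular, the admissible ones are determined by finite diagrams. For this field, irreducible admissible representations are classified [BL, Br] and have Gelfand–Kirillov dimension at most $1$. Finitely generated admissible representations have finite length [Em, §2.3].

For $F\neq\mathbb Q_p$, Paškūnas [Pa04] and Breuil–Paškūnas [BP] constructed supersingular representations inside injective envelopes of diagrams, with no control on their size. Schraen [Sc] and Wu [Wu] proved that supersingular representations are not finitely presented. Irreducible representations need not be admissible; see [LS] and its references.

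For admissible representations, the known results point to the dimension $d$.

- Breuil–Herzig–Hu–Morra–Schraen [BHHMS] obtained dimension $d$ for generic representations of global origin, with $F$ unramified.
- For Banach representations with an infinitesimal character, Dospinescu–Paškūnas–Schraen [DPS] proved that the dimension is less than $2d$.
- For $p>2$, Sorgdrager [So] improved this bound to $d$, and Zhao [Zh] proved equality for infinite-dimensional representations.

These results assume global origin or a Casimir condition. Dospinescu and Schraen [DS, Introduction] conjectured that irreducibility suffices. Their conjecture says that the locally analytic vectors of an absolutely irreducible admissible Banach representation have finite length and only scalar endomorphisms, hence an infinitesimal character. To my knowledge, no irreducible admissible representation of $G$ of dimension greater than $d$ was known.

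### New results

In Theorems A, B and C, assume $F\ne\mathbb Q_p$.

**Theorem A.** *Let $V$ be an irreducible admissible supersingular representation of $G$, and let $W\subset V$ be finite-dimensional and $J$-stable. There are uncountably many non-isomorphic irreducible admissible supersingular representations of $G$ that contain the diagram $W\subset KW$ and are injective as $K$-representations.*

*In particular, over some finite field there are uncountably many absolutely irreducible admissible representations of $G$ of Gelfand–Kirillov dimension $3d=\dim G$.*

Thus no finite part of the coefficient system of a supersingular representation bounds its dimension.

**Theorem B.** *Over some finite extension of $\mathbb Q_p$, the group $G$ has an absolutely irreducible admissible unitary Banach representation whose locally analytic vectors have infinite length and no infinitesimal character.*

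**Theorem C.** *Every irreducible admissible supersingular representation of $G$ is a quotient of a cyclic admissible representation of infinite length.*

**Theorem D.** *Let $H$ be a uniform pro-$p$ group whose $\mathbb Q_p$-Lie algebra is simple. Every nonzero two-sided ideal of $k[[H]]$ has finite codimension.*

Theorem D answers a question from the survey of Ardakov–Brown [AB06]. It was known for open subgroups of $\mathrm{SL}_2(\mathbb Z_p)$ [AWZ]. For larger simple groups there were lower bounds on the heights of ideals [AW].

### Method

We glue a $K$-action and a $J$-action on an injective representation by a Haar-random $I$-automorphism. A fixed subdiagram $W\subset KW$ survives the gluing only with small probability. The expected number of survivors is governed by the Euler characteristic
$$\frac{\dim KW}{q+1}+\frac{\dim W}{2}-\dim W .$$
Section 5 shows that, when $d\geq2$, this is at most $-\eta\dim W$ for suitable truncations of any supersingular representation. Sections 4 and 6 make the count rigorous. The count is modelled on Schofield's theory of general quiver representations [Sf].

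## 2. Preliminaries

Write $\Lambda(H)=k[[H]]$. Duality $V\mapsto V^\vee$ identifies admissible representations of a compact $p$-adic Lie group $H$ with finitely generated $\Lambda(H)$-modules. Admissible representations therefore satisfy the descending chain condition.

**Filtrations.** Let $U$ be uniform with $[U,U]\subset U^{p^3}$, and let $g_1,\dots,g_n$ be an ordered basis. Give $b_i=g_i-1$ positive real weights $w_i$ with $\max w_i\le p\min w_i$. Let $\mathrm{Fil}^N\Lambda(U)$ be the closed span of the monomials of weight at least $N$.

This filtration is multiplicative and independent of the ordering. Commutators raise degree by at least a fixed positive amount, and the graded ring is a polynomial ring.

We use the standard theory of good filtrations [LvO]. They induce good filtrations on submodules, and any two differ by a bounded shift. The support $\mathrm{Ch}(M)$ of $\operatorname{gr}M$ is independent of the good filtration. It is the union of the supports of any submodule and the corresponding quotient. Its dimension is the Gelfand–Kirillov dimension $\dim M$.

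A module is *pure* if all its nonzero submodules have the same dimension. For integer weights we need three further facts.

- **(F1)** A pure module has a good filtration whose graded module is pure [Bj, §3].
- **(F2)** Let $x_1,\dots,x_l\in\operatorname{gr}\Lambda(U)$ be nonzero and homogeneous. The elements whose symbols are monomials in the $x_i$ form an Ore set. The localization of a module $M$ with a good filtration has a separated filtration with graded module $(\operatorname{gr}M)[1/x_1\cdots x_l]$. See [LvO, Ch. IV] and [AWZ, §4].
- **(F3)** Let $D$ be pure of dimension $\gamma$, and put $\mathsf E=\mathrm{Ext}^{n-\gamma}_{\Lambda(U)}(-,\Lambda(U))$. Then $D$ embeds naturally in $\mathsf{EE}D$, which is pure of dimension $\gamma$ with $\mathrm{Ch}(\mathsf{EE}D)\subset\mathrm{Ch}(D)$. The functor $\mathsf E$ inverts injections whose cokernel has dimension at most $\gamma-2$ [Bj]. It commutes canonically with restriction to open subgroups [AB07, §5].

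**Standard monomials.** Let $M$ be a finitely generated graded module of dimension $\gamma$ over a positively graded polynomial ring. Choose homogeneous generators $e_l$ and a monomial order. The standard monomials $x^\alpha e_l$ form a basis of $M$. For a monomial ideal $\mathfrak b$,
$$\dim_k M/\mathfrak bM\le\#\{x^\alpha e_l\text{ standard}:x^\alpha\notin\mathfrak b\}.\tag{2.1}$$
The standard monomials form a finite disjoint union of translates of cones $\mathbb N^S$, where $S$ is a set of at most $\gamma$ variables. We call the sets $S$ of size $\gamma$ *facets*, and count them with repetition.

**Lemma 2.1.** *A set $S$ of $\gamma$ variables is a facet for some order if and only if it is algebraically independent on some $\gamma$-dimensional component of $\operatorname{Supp}M$.*

*Proof.* The second condition says that $k[S]\cap\operatorname{Ann}M=0$. This clearly holds for a facet.

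Conversely, order monomials first by degree and then by the number of factors outside $S$. If $S$ is not a facet, each $k[S]e_l$ contains the largest term of a homogeneous relation. These relations lie in $\bigoplus_l k[S]e_l$. So the $k[S]$-span of the generators is torsion, and a nonzero element of $k[S]$ kills $M$. ∎

**Lemma 2.2.** *Fix a finitely generated $\Lambda(U)$-module $P$. Its quotients $E$ of finite $k$-dimension $w$ satisfy $\dim_k E^U=O(w^{n/(n+1)})$.*

*Proof.* Pass to $\operatorname{gr}E$ and then to an initial monomial module. Neither step decreases the dimension of the socle. The socle is now spanned by the maximal standard monomials.

Of these, $O(T^n)$ have all exponents at most $T$. Those with $i$-th exponent greater than $T$ are the ends of disjoint segments of length greater than $T$, so there are at most $w/T$ of them. Take $T=w^{1/(n+1)}$. ∎

**Supersingularity.** Let $U_j^\pm$ be the upper and lower unipotent subgroups with entries in $\varpi^j\mathcal O_F$. For $j\geq1$, put $T_j=\operatorname{diag}(1+\varpi^j\mathcal O_F,1)$ and $K_j=U_j^+T_jU_j^-$. On $V^{I_1}$ consider the operator
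$$\Phi v=\sum_{u\in U_0^+/U_1^+}utv .$$
We use two standard consequences of [BL]; see also [Pa07, §3].

- If $V$ is admissible and $\Phi$ is not nilpotent, then $V\otimes\bar k$ has a non-supersingular irreducible subrepresentation. Indeed, an eigenvector for $I$ and $\Phi$ with $\Phi$-eigenvalue $\lambda\ne0$ generates a quotient of some $\text{c-Ind}_K^G\sigma/(T-\lambda)$.
- An irreducible admissible $V$ is supersingular exactly when it is infinite-dimensional and $\Phi$ is nilpotent.

Irreducible admissible supersingular representations exist over $k$ [HKV].

## 3. Proof of Theorem D

Conjugation by $p^j$-th powers, Moore determinants and controller subgroups come from [AWZ, Ar]; compare Chai's rigidity argument [Ch]. The additional step is to refilter the algebra by growth rates.

**Step 1: a minimal counterexample.** In a noetherian algebra, an ideal of infinite codimension lies in a prime of infinite codimension. Suppose the theorem fails. Consider all open subgroups $H$ of the given group and all nonzero primes $\mathfrak p\subset\Lambda(H)$ of infinite codimension. Choose a pair for which $A=\Lambda(H)/\mathfrak p$ has minimal Goldie rank.

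Let $H'$ be open and normal in $H$, and let $A'$ be the image of $\Lambda(H')$ in $A$. Since $\Lambda(H)$ is a domain, $A$ is torsion over $\Lambda(H')$. So $A'$ is a proper, infinite-dimensional quotient of $\Lambda(H')$. Since $A$ is prime, $A'$ is semiprime and $H$ permutes its minimal primes transitively.

The elements of $A$ killed on the left by a regular element of $A'$ form a two-sided ideal. This ideal contains no regular element of $A$, so it is zero. Hence the quotient ring of $A'$ embeds in that of $A$, and its Goldie rank is no larger.

By minimality, $A'$ is prime and is again a minimal counterexample. As $A$ is torsion-free over the prime ring $A'$,
$$A'\text{ embeds in a finite power of every nonzero left }A'\text{-submodule of }A.\tag{3.1}$$

**Step 2: the controller.** View $\Lambda(H)$ as the algebra of measures on $H$. The locally constant functions $f$ with $f\cdot\mathfrak p\subset\mathfrak p$ form an algebra stable under left and right translation. This algebra is therefore $C^\infty(H/H_0,k)$ for a closed normal subgroup $H_0$. By simplicity, $H_0$ is trivial or open.

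If $H_0$ were trivial, we could multiply a nonzero element of $\mathfrak p$ by a function to get a measure of nonzero total mass. Such a measure is a unit. So $H_0$ is open, and $\mathfrak p=\bigoplus_{h\in H/H_0}h(\mathfrak p\cap\Lambda(H_0))$. By Step 1 we may replace $H$ by $H_0$. Then
$$\text{only constant functions preserve }\mathfrak p.\tag{3.2}$$

**Step 3: growth rates.** Let $\mathfrak g=\operatorname{Lie}H$, of dimension $n$. Let $v$ be the order function on $A$ for the powers of its maximal ideal. For $\xi\in\mathfrak g$ put
$$\rho(\xi)=\lim_{j\to\infty}p^{-j}\,v(\exp(p^j\xi)-1)\in(0,\infty].$$
The sequence is nondecreasing, because $g^p-1=(g-1)^p$.

The Campbell–Hausdorff formula gives $\exp(p^j\xi)\exp(p^j\xi')=\exp(p^j(\xi+\xi'))\,u$, where $u$ is a $p^{2j-O(1)}$-th power. Thus $\rho(\xi+\xi')\ge\min(\rho(\xi),\rho(\xi'))$. Also $\rho(a\xi)=|a|^{-1}\rho(\xi)$, and $\rho$ is invariant under $\operatorname{Ad}H$. So $\{\rho=\infty\}$ is an ideal of $\mathfrak g$.

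Suppose this ideal is $\mathfrak g$. Take a uniform open normal subgroup $H'$, with augmentation ideal $\mathfrak n$. For large $j$, all $g-1$ with $g\in H'^{p^j}$ map into $\mathfrak n^{np^j+1}A$. They generate an ideal containing $\mathfrak n^{np^j}$. Nakayama's lemma gives $\mathfrak n^{np^j}A=0$, which is false. Hence $1/\rho$ is a norm on $\mathfrak g$.

**Step 4: refiltering.** For large $w$, the lattice $\{\rho\ge w\}$ exponentiates to a uniform open normal subgroup $U$ with $[U,U]\subset U^{p^3}$. Choose an orthogonal basis $\xi_i$ of this lattice. Give $b_i=\exp(\xi_i)-1$ the weight $w_i=\rho(\xi_i)\in[w,pw)$, and let $x_i$ be its symbol. Give the image $A'$ of $\Lambda(U)$ the quotient filtration, and put $\mathrm{Fil}^NA=\mathrm{Fil}^NA'\cdot A$.

*Claim: no nonzero $\mathbb F_p$-linear form in the $x_i$ of a fixed weight $\lambda$ is nilpotent in $\operatorname{gr}A'$.*

For every $\epsilon>0$ we have $v(b_i^a)\ge(1-\epsilon)w_ia-O_\epsilon(1)$. Hence $v\ge(1-\epsilon)N-O_\epsilon(1)$ on $\mathrm{Fil}^NA'$.

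A form as in the claim is the symbol of $b=\exp(\xi)-1$ for some $\xi$ with $\rho(\xi)=\lambda$. If it were nilpotent, then $b^a\in\mathrm{Fil}^{a\lambda+\eta}A'$ for some power $a$ of $p$ and some $\eta>0$. Taking powers would give $\rho(\xi)\ge\lambda+\eta/a$. This proves the claim.

**Step 5: conjugation.** Take $0\ne\xi\in\mathfrak g$, and put $c(h)=\xi-\operatorname{Ad}(h)\xi$ for $h\in H$. This function is not identically zero. Scale $\xi$ so that $\lambda=\min_h\rho(c(h))$ lies in $[w,pw)$. Write $c(h)=\sum c_i(h)\xi_i$, with $c_i(h)\in\mathbb Z_p$, and let $\bar c_i$ be the reduction modulo $p$.

Let $N$ be a large power of $p$, and put $g=\exp(N\xi)$. Uniformly in $h$, the commutator $ghg^{-1}h^{-1}$ equals $\prod_i(1+b_i^N)^{c_i(h)}$ modulo terms of degree at least a positive constant times $N^2$. If $w_i<\lambda$, then $p$ divides $c_i(h)$. So for some $\eta>0$,
$$ghg^{-1}-h\equiv\sum_{w_i=\lambda}\bar c_i(h)\,b_i^N\,h\pmod{\mathrm{Fil}^{(\lambda+\eta)N}\Lambda(U)\cdot\Lambda(H)} .$$
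Integrate this against $\mu\in\mathfrak p$, and let $\mu_i\in A$ be the image of $\bar c_i\cdot\mu$. The left side integrates into $\mathfrak p$, so
$$\sum_{w_i=\lambda}b_i^N\mu_i\in\mathrm{Fil}^{(\lambda+\eta)N}A.\tag{3.3}$$

Choose $h_0$ with $\rho(c(h_0))=\lambda$. By the claim, some minimal prime $\mathfrak q$ of $\operatorname{gr}A'$ does not contain $\ell=\sum_{w_i=\lambda}\bar c_i(h_0)x_i$. Change basis among the $\xi_i$ of weight $\lambda$; this does not change the filtration. We may then assume that $x_1,\dots,x_l$ have weight $\lambda$ and are $\mathbb F_p$-independent modulo $\mathfrak q$, and that the other $x_i$ of weight $\lambda$ lie in $\mathfrak q$.

Since $\mathfrak q$ is minimal, there are a homogeneous $\bar y\notin\mathfrak q$ and a power $a$ of $p$ with $\bar yx_i^a=0$ for each of these other $x_i$. Lift $\bar y$ to $y\in A'$, of degree $\delta$. For each such $i$, the identity
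$$yzb_i^a=z\,yb_i^a+[y,z]\,b_i^a$$
shows that the map $z\mapsto yzb_i^a$ raises degrees in $A'$ by at least $\delta+a\lambda+\eta'$, for a fixed $\eta'>0$. Iterate this $N/a$ times, and multiply (3.3) by $y^{N/a}$. For some $\eta''>0$ we obtain
$$y^{N/a}\sum_{i\le l}b_i^N\mu_i\in\mathrm{Fil}^{(\delta/a+\lambda+\eta'')N}A .$$

Filter $B=\sum_{i\le l}A'\mu_i$ by placing its generators in degree $0$. This differs from the induced filtration by a bounded shift. Therefore
$$\bar y^{N/a}\sum_{i\le l}x_i^N\bar\mu_i=0\quad\text{in }\operatorname{gr}B$$
for all large powers $N$ of $p$.

The Moore determinant $\det(x_i^{Np^j})_{1\le i\le l,\ 0\le j<l}$ is a product of nonzero $\mathbb F_p$-linear forms in $x_1,\dots,x_l$. So it is not in $\mathfrak q$, and $(\operatorname{gr}B)_{\mathfrak q}=0$. By (3.1), $B=0$.

Thus $\bar c_1,\dots,\bar c_l$ preserve $\mathfrak p$. By (3.2) they are constant. They vanish at $h=1$, so they are zero. Hence $\ell\in\mathfrak q$, a contradiction. ∎

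## 4. Counting homomorphisms

From now on, fix a large integer $m$ and put
$$U=U_m^+T_{m+1}U_{m+1}^- .$$
This is a uniform normal subgroup of $J$, of dimension $n=3d$, containing $K_{m+1}$. Its Lie algebra is simple over $\mathbb Q_p$.

For $H\in\{K,I,J\}$ and a finitely generated $\Lambda(H)$-module $M$, put $\operatorname{rk}_HM=\operatorname{rank}_{\Lambda(U)}M/[H:U]$. Thus
$$\operatorname{rk}_K=\frac{\operatorname{rk}_I}{q+1},\qquad \operatorname{rk}_J=\frac{\operatorname{rk}_I}{2}.$$

The next lemma adapts Stafford's argument [St] that holonomic modules are cyclic. Its use for rank functions follows [JL].

**Lemma 4.1.** *Every finitely generated torsion $\Lambda(U)$-module has a submodule of finite codimension generated by $n$ elements.*

*Proof.* It suffices to show that if $M$ is torsion of dimension at most $\gamma$, with $\gamma\geq1$, then $\dim M/\Lambda x<\gamma$ for some $x$. We use induction on the $\gamma$-dimensional multiplicity. We may divide by the largest submodule of smaller dimension, and so assume that $M$ is pure of dimension $\gamma$.

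Choose a nonzero submodule $M_0$ of minimal multiplicity. All its proper quotients have dimension less than $\gamma$. By induction there is $x$ with $\dim M/(M_0+\Lambda x)<\gamma$.

Choose $a\ne0$ with $ax=0$. By Theorem D the module $M_0$ is faithful, so $ax_0\ne0$ for some $x_0\in M_0$. Then $\Lambda(x+x_0)$ meets $M_0$ nontrivially, so $x+x_0$ has the required property. ∎

**Proposition 4.2.** *Let $H\in\{K,I,J\}$, let $M$ be a finitely generated $\Lambda(H)$-module, and let $\epsilon>0$. There is $C$ such that every finite $\Lambda(H)$-module $E$ satisfies*
$$\bigl|\dim_k\operatorname{Hom}_H(M,E)-\operatorname{rk}_H(M)\dim_kE\bigr|\le\epsilon\dim_kE+C\dim_kE^U.$$

*Proof.* Suppose first that $M$ is torsion. Lemma 4.1 applied to $M^a$ gives
$$a\dim_k\operatorname{Hom}_U(M,E)\le n\dim_kE+C_a\dim_kE^U .$$
Taking $a$ large proves this case.

In general, note that $H$ has no nontrivial finite normal subgroup. So $\Lambda(H)$ is prime [AB07, Theorem A], and its quotient ring is simple artinian. Choose integers $a,b$ with $b/a=\operatorname{rk}_HM$. Clearing denominators gives maps $\Lambda(H)^b\to M^a$ and $M^a\to\Lambda(H)^b$ with torsion cokernels. Apply $\operatorname{Hom}_H(-,E)$ to both maps and use the torsion case. ∎

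Let $V,V'$ be admissible $H$-representations, and let $W$ range over the finite-dimensional subrepresentations of $V$. Proposition 4.2 and Lemma 2.2 give
$$\dim_k\operatorname{Hom}_H(W,V')=\operatorname{rk}_H(V'^\vee)\dim_kW+o(\dim_kW).\tag{4.1}$$

## 5. Supersingular representations expand poorly

Choose an increasing, strictly convex function $\omega:\frac12\mathbb Z_{\ge0}\to\mathbb Z_{>0}$ with $\omega(r+e)=p\,\omega(r)$. One is obtained by approximating a large multiple of $p^{r/e}$. Filter $\Lambda(U)$ by giving $g-1$ the weight
$$\omega(j+\tfrac12),\qquad \omega(j),\qquad \omega(j-\tfrac12)$$
for $g$ of exact level $j$ in $U_j^+$, $T_j$, $U_j^-$ respectively. These weights depend only on the Moy–Prasad depth at the midpoint of the edge fixed by $I$. So the filtration is $J$-invariant.

Write $\deg$ for the degree function and put $R=\operatorname{gr}\Lambda(U)$. On $\Lambda(K_{m+1})$ define
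$$\deg_K\mu=\min_{g\in K}\deg(g\mu g^{-1}).$$
For a representation $V$, let $V[N]$ be the subspace killed by all $\mu$ with $\deg\mu\ge N$. Let $V\langle N\rangle$ be the subspace killed by all $\mu$ with $\deg_K\mu\ge N$. For a $G$-representation, $V[N]$ is $J$-stable, $V\langle N\rangle$ is $K$-stable, and $V[N]\subset V\langle N\rangle$.

**Theorem 5.1.** *Let $d\ge2$, and let $V$ be irreducible, admissible and supersingular. There is $\eta>0$ such that, for all large $N$,*
$$\dim_kV\langle N\rangle\le(q+1)\left(\tfrac12-\eta\right)\dim_kV[N].$$

Put $D=V^\vee$ and $\gamma=\dim D\ge1$. The largest submodule of $D$ of smaller dimension is $G$-stable, so $D$ is pure. We assume that the theorem fails and show that $\Phi$ is not nilpotent.

### Step 1: approximate Casimir elements

The symbols below are versions of the Casimir relations in [BHHMS, So].

For $j\ge m+1$, let $\mathfrak c_j\subset\Lambda(K_j)$ be the ideal generated by $K_{j+1}-1$ and the $p$-th power of the augmentation ideal. Its elements have degree at least $\omega(j+\frac12)$. The truncated logarithm
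$$g\mapsto\sum_{a=1}^{p-1}(-1)^{a-1}(g-1)^a/a$$
induces a $K$-equivariant linear map
$$(K_j/K_{j+1})\otimes_{\mathbb F_p}k=\bigoplus_{\sigma:\mathbb F_q\to k}\mathfrak{pgl}_2(k)\longrightarrow\Lambda(K_j)/\mathfrak c_j .$$

Fix $\sigma$. Using linear combinations of truncated logarithms, lift $E_{12},E_{11},E_{21}$ to elements $x_j\in\Lambda(U_j^+)$, $h_j\in\Lambda(T_j)$, $z_j\in\Lambda(U_j^-)$. Put
$$Q_j=h_j^2+x_jz_j,\qquad B_j=x_jz_{j+1}+2h_jh_{j+1}+z_jx_{j+1}.$$
By strict convexity, $Q_j$ has the same symbol as $h_j^2$, of degree $2\omega(j)$. Likewise $B_j$ has the same symbol as $x_jz_{j+1}$, of degree $2\omega(j+\frac12)$.

The form $E_{11}^2+E_{12}E_{21}$ is minus the determinant on the dual space $\mathfrak{sl}_2$. So it and its polarization are invariant, also for $p=2$. Conjugation by $K$ therefore has the following effect.

- It changes $Q_j$ by terms of degree at least $\omega(j-\frac12)+\omega(j+\frac12)$, and by commutators of degree at least $\omega(2j-\frac12)$.
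- It changes $B_j$ by terms of degree at least $\min\{2\omega(j+\frac12),\ \omega(j-\frac12)+\omega(j+\frac32)\}$.

Consequently
$$\deg_KQ_j=\deg Q_j,\quad \deg_KB_j=\deg B_j,\quad \deg_Kz_{j+1}=\deg z_{j+1},\quad \deg_Kx_j\ge\omega(j-\tfrac12).\tag{5.1}$$

Let $i$ run over the $d$ pairs $(j,\sigma)$ with $m+1\le j\le m+e$. Let $X_i,Y_i,Z_i$ be the symbols of $x_j,Q_j,z_{j+1}$. Then $R$ is finite over the polynomial ring $R_0=k[X_i,Y_i,Z_i]$. The element $\Pi$ interchanges $X_i$ and $Z_i$ and fixes $Y_i$. Put
$$\tau_i=\frac{\omega(j+\frac12)}{\omega(j-\frac12)}>1,\qquad\text{so that}\qquad\prod_i\tau_i=q .$$

For a monomial $u=\prod X_i^{a_i}Y_i^{b_i}Z_i^{c_i}$, define
$$\nu(u)=\deg u-\sum_i(1-\tau_i^{-1})\deg(X_i)\max(a_i-c_i,0).$$
By (5.1), $u$ is the symbol of an element $\mu$ with $\deg_K\mu\ge\nu(u)$.

### Step 2: a volume inequality

Filter $D$ by $\mathrm{Fil}^N\Lambda(U)\cdot D$, and put $M=\operatorname{gr}D$. Let $\mathfrak b_N\subset R_0$ be generated by the monomials with $\nu\ge N$. Since $\Pi$ acts on $M$, Step 1 gives
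$$\dim_kV\langle N\rangle\le\dim_kM/\mathfrak b_NM=\dim_kM/\Pi(\mathfrak b_N)M.\tag{5.2}$$

Choose a monomial order for $M$ over $R_0$. Whenever a facet contains both $X_i$ and $Z_i$, cut its cone along $a_i=c_i$. This replaces the generators $X_i,Z_i$ by either $X_iZ_i,X_i$ or $X_iZ_i,Z_i$. We obtain finitely many simplicial cones $\mathcal C$, on each of which $\nu$ is linear.

Let $A(\mathcal C)$ be the set of $i$ for which $X_i$ is a generator of $\mathcal C$. Define $A'(\mathcal C)$ in the same way using $Z_i$. These two sets are disjoint. Put $\tau_A=\prod_{i\in A}\tau_i$, and let $\operatorname{vol}(\mathcal C)^{-1}$ be $\gamma!$ times the product of the degrees of the generators.

Counting lattice points and using (2.1) and (5.2), we get
$$\dim_kV[N]=N^\gamma\sum_{\mathcal C}\operatorname{vol}(\mathcal C)+o(N^\gamma),$$
$$2\dim_kV\langle N\rangle\le N^\gamma\sum_{\mathcal C}\operatorname{vol}(\mathcal C)\bigl(\tau_{A(\mathcal C)}+\tau_{A'(\mathcal C)}\bigr)+o(N^\gamma).$$
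For disjoint sets $A$ and $A'$,
$$\tau_A+\tau_{A'}\le\tau_A\tau_{A'}+1\le q+1 .$$
Equality holds throughout only if one of the sets contains all $d$ indices.

We assumed that the theorem fails, so equality holds for every cone and every order. If a facet contained both $X_i$ and $Z_i$, two of its cones would have pairs $(A,A')$ differing only at $i$. This is impossible because $d\ge2$. Hence:

*Every facet contains either all the $X_i$ and no $Z_i$, or all the $Z_i$ and no $X_i$.*

Now take a $\gamma$-dimensional component of $\mathrm{Ch}(D)$. By Lemma 2.1, every transcendence basis of its function field chosen from the $X_i,Y_i,Z_i$ has one of these two types. Any two such bases are connected by exchanges of one element. Since $d\ge2$, they all have the same type.

In the first case each $Z_i$ is algebraic over $k$. Being homogeneous of positive degree, it vanishes on the component. Moreover, the $Y_i$ have transcendence degree $\gamma-d$ there. The second case is symmetric.

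By (F1), $\mathrm{Ch}(D)$ is equidimensional. We conclude that
$$\mathrm{Ch}(D)=C^+\cup C^-,\qquad C^+\subset\{Z=0\},\qquad C^-\subset\{X=0\},$$
$$\dim(C^+\cap C^-)\le\gamma-d\le\gamma-2 .$$
The group $I$ preserves $C^+$ and $C^-$, and $\Pi$ interchanges them.

### Step 3: splitting the module

This step is an analogue of Grothendieck's connectedness theorem.

By (F1), choose a new good filtration on $D$ with $M=\operatorname{gr}D$ pure. By prime avoidance, there are homogeneous $x,y\in R$ vanishing on $C^-$ such that $C^+\cap\{x=y=0\}$ has dimension $\gamma-2$. Neither of them vanishes on a component of $C^+$. So $M[1/x]$ and $M[1/y]$ embed in $M[1/xy]$.

Their intersection is finitely generated. To see this, let $M'$ be the image of $M$ in $M[1/xy]$. Then $M[1/x]=M'[1/x]$ and $M[1/y]=M'[1/y]$. Extend $x,y$ to a homogeneous system of parameters for $M'$. The pure module $M'$ embeds in a finite free module over the parameter ring, and $M'[1/x]\cap M'[1/y]$ lies in that free module.

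Let $Q^+$ be the image of $D$ in its localization at $x,y$ given by (F2), with the induced filtration. The maps from the localization at $x$ and from the localization at $y$ are injective on graded modules. Hence
$$\operatorname{gr}Q^+\subset M[1/x]\cap M[1/y].$$
So the filtration on $Q^+$ is good, and $\mathrm{Ch}(Q^+)\subset C^+$. The graded module of $\ker(D\to Q^+)$ maps to zero in $M[1/xy]$, so it is supported in $C^-$.

Define $Q^-$ symmetrically. The kernel of $D\to Q^+\oplus Q^-$ is supported in $C^+\cap C^-$, so it is zero by purity. The cokernel is a quotient of both $Q^+$ and $Q^-$, so its dimension is at most $\gamma-2$. By (F3),
$$\widehat D:=\mathsf{EE}D=D^+\oplus D^-,\qquad \mathrm{Ch}(D^\pm)\subset C^\pm .$$
By functoriality and compatibility with restriction, $G$ acts on $\widehat D$, and the embedding $D\subset\widehat D$ is $G$-equivariant.

There is no nonzero map between $D^+$ and $D^-$, in either direction, that is equivariant for some $K_j$. Its image would have dimension $\gamma$ by purity, and would be supported in $C^+\cap C^-$. Here supports over smaller groups are identified by the purely inseparable extensions $\operatorname{gr}\Lambda(K_j)\subset R$.

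It follows that the projector $\varepsilon$ onto $D^-$ commutes with every endomorphism of $\widehat D$ that is equivariant for an open subgroup. For the same reason, $I$ preserves $D^\pm$ and $\Pi$ interchanges them.

### Step 4: the conjugates of the projector are orthogonal

The projectors $\varepsilon$ and $s\varepsilon s^{-1}$ commute. The image $D'$ of their product is an $s$-stable $\Lambda(K_{m+1})$-submodule of $D^-$. Suppose that $D'\neq0$, so that $\dim D'=\gamma$.

On $\Lambda(K_{m+1})$, compare $\mathrm{Fil}$ with its conjugate ${}^s\mathrm{Fil}$. They are defined by the same ordered basis, with the weights of $U_j^+$ and $U_j^-$ interchanged. Since $D'$ is $s$-stable,
$$\dim_kD'/\mathrm{Fil}^ND'=\dim_kD'/{}^s\mathrm{Fil}^ND' .$$

By Lemma 2.1 and the description of $C^-$, each facet of $\operatorname{gr}D'$ contains no $U^+$-variable and at least one $U^-$-variable. Passing to ${}^s\mathrm{Fil}$ strictly increases the weights of the $U^-$-variables and fixes those of the $T$-variables. By (2.1), the right side is then asymptotically smaller than the left by a constant factor. This is a contradiction, so $D'=0$.

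Since $K$ acts doubly transitively on $K/I$, the $q+1$ conjugates of $\varepsilon$ under $K$ are pairwise orthogonal.

### Step 5: conclusion

Dualizing gives an admissible representation $\widehat V=\widehat V^+\oplus\widehat V^-$ and a surjection $\widehat V\to V$. Let $V_0$ be its kernel.

For $u\in U_0^+/U_1^+$, the spaces $ut\widehat V^+=us\widehat V^-$ are the $q$ other conjugates of $\widehat V^-$. By Step 4, their sum is direct and lies in $\widehat V^+$.

Put $L_0=V_0\cap\widehat V^+$ and $L_{j+1}=\bigoplus_uutL_j$. This is a descending chain of $I$-subrepresentations of $\widehat V$, so it stabilizes. By directness, $L_{j+2}=L_{j+1}$ implies $L_{j+1}=L_j$. Hence $L_0=\bigoplus_uutL_0$.

Let $V^+\cong\widehat V^+/L_0$ be the image of $\widehat V^+$ in $V$. It is nonzero, because $V=V^++\Pi V^+$. By the preceding paragraph, the sum $\sum_uutV^+\subset V^+$ is direct. So $\Phi$ is an injective endomorphism of the nonzero space $(V^+)^{I_1}$. This contradicts supersingularity and proves Theorem 5.1. ∎

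## 6. Random gluing

Let $\Omega$ be an admissible $G$-representation that is injective over $K$. Put $P=\Omega^\vee$. It is free over $\Lambda(U)$, so its nonzero submodules have positive rank.

The group $\operatorname{Aut}_I(\Omega)$ is profinite, and we give it Haar probability measure. For $\alpha\in\operatorname{Aut}_I(\Omega)$, let $\Omega_\alpha$ be the representation of $G=K*_IJ$ on the space $\Omega$ in which $K$ acts as before and $g\in J$ acts by $\alpha g\alpha^{-1}$.

**Theorem 6.1.** *Let $d\ge2$. For almost every $\alpha$, no proper subrepresentation of $\Omega_\alpha$ is irreducible and supersingular.*

### Counting truncated submodules

For $H=J$, let $\mathfrak a_N\subset\Lambda(H)$ be the ideal generated by the elements with $\deg\ge N$. For $H=K$, use $\deg_K$ instead. In both cases the ideals are two-sided and $\mathfrak a_a\mathfrak a_b\subset\mathfrak a_{a+b}$.

Both degree functions are bounded above and below by constant multiples of the augmentation-adic order. So Artin–Rees shows that every submodule $L\subset P$ satisfies, for some integer $C$,
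$$L\cap\mathfrak a_aP\subset\mathfrak a_{\lfloor a/C\rfloor}L\quad\text{for all }a.\tag{6.1}$$
Let $\mathcal L_H(r,C)$ be the set of $\Lambda(H)$-submodules $L\subset P$ that satisfy (6.1) and
$$\dim_k\operatorname{Hom}_H(L,E)\le r\dim_kE+C\dim_kE^U\quad\text{for all finite }E.\tag{6.2}$$
By Proposition 4.2, each $L$ lies in $\mathcal L_H(\operatorname{rk}_HL+\epsilon,C)$ for large $C$.

**Lemma 6.2.** *Fix $r$ and $C$. Uniformly for $N\le Cw$, the number of submodules of codimension at most $w$ of the form $L+\mathfrak a_NP$, with $L\in\mathcal L_H(r,C)$, is at most $|k|^{rw+o(w)}$.*

*Proof.* We may assume $N\ge C$. Put $a_0=C$ and $a_{i+1}=\min(N,a_i+\lfloor a_i/C\rfloor)$. This sequence reaches $N$ in $O(\log w)$ steps. Fix the codimensions $w_i$ of the modules $L+\mathfrak a_{a_i}P$. There are $w^{O(\log w)}$ choices for these, and boundedly many choices for $L+\mathfrak a_{a_0}P$.

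Write $a=a_i$ and $b=a_{i+1}$. Suppose that $L$ and $L'$ lie in the family, have the chosen codimensions, and satisfy $L+\mathfrak a_aP=L'+\mathfrak a_aP$. By (6.1),
$$L'\cap\mathfrak a_aP\subset\mathfrak a_{\lfloor a/C\rfloor}(L+\mathfrak a_aP)\subset L+\mathfrak a_bP .$$
The same holds with $L$ and $L'$ interchanged.

For $x\in L$, choose $x'\in L'$ with $x'-x\in\mathfrak a_aP$. The first inclusion shows that $x\mapsto x'-x$ is a well-defined homomorphism
$$\theta:L\longrightarrow E=(L+\mathfrak a_aP)/(L+\mathfrak a_bP).$$
The second inclusion shows that
$$L'+\mathfrak a_bP=\{x+y:\ x\in L,\ y\in\mathfrak a_aP,\ y\text{ maps to }\theta(x)\}.$$

So, for fixed $L$, the homomorphism $\theta$ determines $L'+\mathfrak a_bP$. By (6.2) and Lemma 2.2, there are at most
$$|k|^{\,r(w_{i+1}-w_i)+O(w^{n/(n+1)})}$$
choices at step $i$. Multiplying over all steps proves the lemma. ∎

### Proof of Theorem 6.1

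Let $W\subset\Omega$ be an $I$-subrepresentation of finite dimension $w$. By injectivity and the Krull–Schmidt theorem, $\operatorname{Aut}_I(\Omega)$ acts transitively on the $I$-embeddings $W\to\Omega$. So $\alpha|_W$ is uniformly distributed among them.

Adding to the inclusion any homomorphism that vanishes on $W^{I_1}$ gives an embedding. Since $\Omega^{I_1}$ is finite, (4.1) yields
$$\#\{I\text{-embeddings }W\to\Omega\}=|k|^{\operatorname{rk}_I(P)\,w+o(w)}.\tag{6.3}$$

Suppose that $\pi\subsetneq\Omega_\alpha$ is irreducible and supersingular. In the original representation $\Omega$, the subspace $\pi$ is $K$-stable and the subspace $\pi'=\alpha^{-1}\pi$ is $J$-stable. Their annihilators $L,L'\subset P$ have the same rank $r>0$ over $I$.

Take a rational $\eta>0$ as in Theorem 5.1, and put $\epsilon=r\eta/(q+7)$. For some integer $C$, the following conditions hold.

1. $L\in\mathcal L_K(\frac r{q+1}+\epsilon,C)$ and $L'\in\mathcal L_J(\frac r2+\epsilon,C)$.
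2. For all finite $E$, we have $\dim_k\operatorname{Hom}_I(\pi^\vee,E)\le(\operatorname{rk}_IP-r+\epsilon)\dim_kE+C\dim_kE^U$.
3. For all $N\ge C$, we have $\dim_k\pi[N]\ge N/C$ and $\dim_k\pi\langle N\rangle\le(q+1)(\frac12-\eta)\dim_k\pi[N]$.

There are countably many triples $(r,\eta,C)$. Fix one, and let $\mathcal B$ be the set of $\alpha$ that admit such a $\pi$. It suffices to show that $\mathcal B$ is null.

Fix $N\ge C$ and $w\ge N/C$. Consider all pairs $(W,W')=(\pi[N],\pi'[N])$ of dimension $w$ that arise from elements of $\mathcal B$. The subspace $W$ is determined by $\pi\langle N\rangle$. By conditions 1 and 3 and Lemma 6.2, the number of pairs is at most $|k|^{\kappa w+o(w)}$, where
$$\kappa=\Bigl(\frac r{q+1}+\epsilon\Bigr)(q+1)\Bigl(\frac12-\eta\Bigr)+\frac r2+\epsilon\ \le\ r-r\eta+\frac{q+3}{2}\,\epsilon .$$

For each pair, the number of $I$-isomorphisms $W'\to W$ is at most $|\operatorname{Hom}_I(W,\pi)|$. By condition 2 and Lemma 2.2, this is at most $|k|^{(\operatorname{rk}_IP-r+\epsilon)w+o(w)}$. By (6.3),
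$$\operatorname{Prob}(\alpha W'=W)\le|k|^{-(r-\epsilon)w+o(w)}.$$
All error terms depend only on $\Omega$, $r$, $\eta$ and $C$. Our choice of $\epsilon$ gives $\kappa-(r-\epsilon)\le-r\eta/2$.

Every $\alpha\in\mathcal B$ satisfies $\alpha W'=W$ for one of these pairs, for some $w\geq N/C$. So $\mathcal B$ lies in a set of measure at most
$$\sum_{w\ge N/C}|k|^{-r\eta w/2+o(w)} .$$
This tends to $0$ as $N\to\infty$. ∎

## 7. Proofs of Theorems A, B and C

We first give a version, valid for all $p$, of the construction in [Pa04, BP].

**Lemma 7.1.** *Every admissible $G$-representation $V$ embeds in an admissible $G$-representation $\Omega$ that is injective over both $K$ and $J$. If $V$ is irreducible and supersingular, we can arrange that all irreducible subrepresentations of $\Omega\otimes\bar k$ are supersingular.*

*Proof.* Let $\Omega_0$ be the injective envelope of $V|_K$. The multiplicity of a character $\chi$ in its $I$-socle is $\dim_k\operatorname{Hom}_K(\operatorname{Ind}_I^K\chi,\Omega_0)$. This number is unchanged when $\chi$ is replaced by $\chi^\Pi$, because the two induced representations have the same composition factors. So $\Omega_0$ and its conjugate $\Omega_0^\Pi$ are isomorphic over $I$.

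Both contain $V$. By Krull–Schmidt, we may choose the isomorphism to be the identity on $V$. This makes $\Omega_0$ a representation of the index two subgroup $G^0=K*_I\Pi K\Pi^{-1}$, in which $V$ is an essential subrepresentation.

Put $\Omega=\operatorname{Ind}_{G^0}^G\Omega_0$. Its restriction to $J$ is $\operatorname{Ind}_I^J\Omega_0$, which is injective. It is also injective over $K$, because $[K:I]$ is prime to $p$.

Every irreducible subrepresentation of $\Omega\otimes\bar k$ lies in $\operatorname{Ind}_{G^0}^GV\otimes\bar k$. The constituents of the latter are twists of those of $V\otimes\bar k$. ∎

**Proof of Theorem A.** Take $\Omega\supset V$ from Lemma 7.1. Then $\Phi$ is nilpotent on $\Omega^{I_1}$, and $\Omega$ has no nonzero finite-dimensional subrepresentation.

Let $\mathcal U$ be the open subgroup of those $\alpha$ that fix $W+\Omega^{I_1}$ pointwise. For $\alpha\in\mathcal U$, the representation $\Omega_\alpha$ contains the diagram $W\subset KW$ and has the same operator $\Phi$ as $\Omega$.

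A finite-dimensional irreducible subrepresentation of $\Omega_\alpha$ would be a character. It would lie in $\Omega^{I_1}$, and so would be a subrepresentation of $\Omega$. Hence every irreducible subrepresentation of $\Omega_\alpha$ is supersingular. At least one exists, by the descending chain condition. By Theorem 6.1, **$\Omega_\alpha$ is irreducible for almost every $\alpha\in\mathcal U$.**

Next we show that each isomorphism class among these representations has measure zero. After translating $\alpha$, we may assume that $\Omega$ itself is irreducible and supersingular. Then $\Omega_\alpha\cong\Omega$ exactly when $\alpha\in\operatorname{Aut}_K(\Omega)\operatorname{Aut}_J(\Omega)$.

Put $w=\dim_k\Omega[N]$ and $r=\operatorname{rk}_IP$. By Theorem 5.1 and (4.1), such $\alpha$ have at most
$$|\operatorname{Hom}_K(\Omega\langle N\rangle,\Omega)|\cdot|\operatorname{Hom}_J(\Omega[N],\Omega)|\le|k|^{r(1-\eta)w+o(w)}$$
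distinct restrictions to $\Omega[N]$. By (6.3), they form a null set. So uncountably many classes occur.

Finally, the endomorphism ring $k'$ of an irreducible $\Omega_\alpha$ acts faithfully on the finite space $\Omega^{I_1}$, so it is a finite field. Viewed over $k'$, the representation $\Omega_\alpha$ is absolutely irreducible. It remains injective over $K$ and $J$, being a direct summand of $\Omega_\alpha\otimes_kk'$. Its dual is free over $k'[[U]]$, so its dimension is $3d$. Some field $k'$ occurs for uncountably many classes. ∎

**Proof of Theorem B.** Take an absolutely irreducible $\Omega$ over a finite field $k'$ as just constructed. Let $\mathcal O$ be the ring of Witt vectors of $k'$, and put $E=\mathcal O[1/p]$.

Lift $\Omega^\vee$ to a projective $\mathcal O[[K]]$-module and to a projective $\mathcal O[[J]]$-module. Both are projective over $\mathcal O[[I]]$, so the identity of $\Omega^\vee$ lifts to an $I$-isomorphism between them. Since $G=K*_IJ$, we obtain a lift $\widetilde P$ with an action of $G$.

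Then $\mathfrak B=\operatorname{Hom}^{\rm cont}_{\mathcal O}(\widetilde P,E)$ is an admissible unitary Banach representation with reduction $\Omega$. A nonzero closed subrepresentation has nonzero reduction inside $\Omega$, so it equals $\mathfrak B$. The same holds after any finite extension of $E$. Thus $\mathfrak B$ is absolutely irreducible.

On the other hand, $\mathfrak B|_U\cong C(U,E)^a$ for some $a\ge1$. Its locally analytic vectors are $C^{\rm an}(U,E)^a$, on which the enveloping algebra of $\operatorname{Lie}G$ acts faithfully. So there is no infinitesimal character.

By Schur's lemma [DS, Theorem 1.1], a Casimir operator is algebraic on every admissible locally analytic representation of finite length. Hence these locally analytic vectors also have infinite length. ∎

**Proof of Theorem C.** Let $V$ be irreducible, admissible and supersingular. The parabolic induction of the representation $C^\infty(F^\times/\varpi^{\mathbb Z},k)$ of the torus is admissible and has infinite length. Embed it in a representation $\Omega$ as in Lemma 7.1.

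For $\beta$ in the profinite group $\operatorname{Hom}_I(V,\Omega)$, twist the $J$-action on $V\oplus\Omega$ by the automorphism $(v,x)\mapsto(v,x+\beta v)$. This gives an admissible extension
$$0\to\Omega\to E_\beta\to V\to0 .$$
Fix $0\neq v\in V$, and let $E'_\beta$ be the subrepresentation generated by $(v,0)$. It surjects onto $V$. We show that $E'_\beta\cap\Omega$ has infinite length for almost every $\beta$.

Since $\Omega$ is a countable set, it has only countably many subrepresentations of finite length. Fix one, $\Sigma$. It is proper, so $r=\operatorname{rk}_I(\Omega/\Sigma)^\vee$ is positive.

Suppose that $E'_\beta\cap\Omega=\Sigma$. Then $E'_\beta/\Sigma$ splits the surjection $E_\beta/\Sigma\to V$. This means that
$$\beta\bmod\Sigma\ \in\ \operatorname{Hom}_K(V,\Omega/\Sigma)+\operatorname{Hom}_J(V,\Omega/\Sigma).$$

Restrict to $W=V[N]$, of dimension $w$. By Theorem 5.1 and (4.1), the right side gives at most $|k|^{r(1-\eta)w+o(w)}$ maps. By injectivity of $\Omega$, the left side is uniformly distributed on $\operatorname{Hom}_I(W,\Omega)/\operatorname{Hom}_I(W,\Sigma)$. This set has $|k|^{rw+o(w)}$ elements, again by (4.1).

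Letting $N\to\infty$ shows that the event $E'_\beta\cap\Omega=\Sigma$ has measure zero. Taking the union over all $\Sigma$ completes the proof. ∎
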